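\documentclass[a4paper,11pt]{amsart}

\usepackage{a4wide}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}

\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2.2em}

\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathcal E}
\newcommand{\U}{\mathcal U}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Mult}{\operatorname{Mult}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title[Grothendieck operator algebras]
{Non-self-adjoint operator algebras with the Grothendieck property}
\author{Claude}
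\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that nest algebras, maximal subdiagonal algebras of
$\sigma$-finite von Neumann algebras, and multiplier algebras of complete
Pick spaces are Grothendieck spaces with Pe\l czy\'nski's property $(V)$.
Examples are the upper triangular operators on $\ell_2$, the algebra
$H^\infty(\mathbb D,B(\ell_2))$, and the multipliers of the Drury--Arveson
and Dirichlet spaces.  The proof goes through one criterion, which also
gives the theorems of Bourgain for $H^\infty$ and of Pfitzner for von
Neumann algebras.  The estimates are uniform, so the conclusions extend to
$\ell_\infty$-sums, ultraproducts and all duals of even order.
\end{abstract}

\maketitle

\section{Introduction}

A Banach space $X$ has the \emph{Grothendieck property} if the weak and
weak-star topologies of $X^*$ have the same convergent sequences.
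Gonz\'alez and Kania \cite{GK26} recently showed that $\ell_\infty$ has as
many non-isomorphic Grothendieck subspaces as cardinality permits.  Their
examples are kernels of maps onto reflexive spaces, and they inherit the
property from $\ell_\infty$.  Deciding whether a space that arises in
analysis has the property is a different matter, and the list of positive
answers is short \cite{GK21}.  Two of its deepest entries are Bourgain's
theorem for $H^\infty$ \cite{Bourgain} and Pfitzner's theorem for von
Neumann algebras \cite{Pfitzner}.  The first relies on pointwise estimates
for analytic functions and the second on spectral projections.  Neither
applies to an algebra that is both noncommutative and non-self-adjoint,
such as the upper triangular operators on $\ell_2$.

Our main result covers three standard families of non-self-adjoint operator
algebras.  The definitions are recalled in Section~\ref{sec:prelim}.

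\begin{maintheorem}\label{thm:main}
The following algebras are Grothendieck spaces and have property $(V)$:
\begin{enumerate}
\item every nest algebra on a Hilbert space;
\item every maximal subdiagonal algebra, or noncommutative $H^\infty$, of a
$\sigma$-finite von Neumann algebra;
\item the multiplier algebra of every irreducible complete Pick space.
\end{enumerate}
\end{maintheorem}

When the predual is separable, each of these algebras is isometric to a
weak-star closed Grothendieck subspace of $\ell_\infty$.  The conclusion
holds with one constant for all of them, and this gives a stronger
statement.

\begin{maintheorem}\label{thm:uniform}
Let $X$ be an $\ell_\infty$-sum or an ultraproduct of any family of
algebras from Theorem~\ref{thm:main}, or a dual of even order of such a
space.  Then $X$ has property $(V)$, and every bounded sequence $(f_n)$ in
$X^*$ satisfies
\begin{equation}\label{eq:quant}
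 \sup_{z\in B_{X^{**}}}\limsup_n|z(f_n)|
 \leqslant 3\sup_{x\in B_X}\limsup_n|f_n(x)|.
\end{equation}
In particular, $X$ is Grothendieck and $X^*$ is weakly sequentially
complete.
\end{maintheorem}

Both theorems come from a criterion for general operator algebras.  A
\emph{cut-off} of an element $h$ is a contraction in the algebra which is
almost orthogonal to $h$ on both sides.  The \emph{cut-off property} of
Definition~\ref{def:cutoff} says that elements which are small on average
have cut-offs which are close to $1$ on average.

\begin{maintheorem}\label{thm:criterion}
A closed unital subalgebra of a $C^*$-algebra with the cut-off property has
property $(V)$.  If it is also a dual Banach space, then it satisfies
\eqref{eq:quant}.
\end{maintheorem}

The closest earlier results on these algebras concern their preduals.
Ueda \cite{Ueda} proved that the predual of a finite subdiagonal algebra is
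an $L$-summand in its bidual.  Kennedy and Yang \cite{KY} obtained such a
decomposition for a class containing the multipliers of the Drury--Arveson
space.  These results control sequences of weak-star continuous
functionals, whereas the Grothendieck property involves all functionals.
Quantitative forms of the Grothendieck property and of Pfitzner's theorem
appear in \cite{Bendova,Krulisova}.  Recent work treats $\ell_\infty(E)$ for
super-reflexive $E$ \cite{LLWZ} and noncommutative Marcinkiewicz spaces
\cite{GHX}.  To our knowledge, Theorem~\ref{thm:main} is new even for the
upper triangular operators.

To prove Theorem~\ref{thm:criterion} we build a copy of $c_0$ from products
of cut-offs, as Delbaen \cite{Delbaen}, Kislyakov \cite{Kislyakov75} and
Bourgain \cite{Bourgain} did for function algebras.  The main task is to
construct the cut-offs.  In the commutative theory one majorises a weight
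by an analytic function with bounded argument; see \cite{Kislyakov99}.  We
take high roots $a$ and $b$ of two accretive majorants, one for a given
state and one for the element to be cut off, and use
\[
 a\,(a^2+b^2)^{-1}a .
\]
By an inequality of Kato, this element is close to a positive contraction,
even when $a$ and $b$ do not commute.  Section~\ref{sec:prelim} reduces the
problem to two basic kinds of algebra and records the facts about
fractional powers.  Theorem~\ref{thm:criterion} is proved in
Section~\ref{sec:criterion}, the cut-offs are constructed in
Section~\ref{sec:construction}, and Theorems~\ref{thm:main}
and~\ref{thm:uniform} are deduced in Section~\ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}

Scalars are complex, and $B_X$ is the closed unit ball of $X$.  For an
operator $h$ we write
\[
 \re h=\tfrac12(h+h^*),\qquad \im h=\tfrac1{2i}(h-h^*),\qquad
 [h]=h^*h+hh^*.
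\]
The letter $C$ denotes an absolute constant and $C_m$ a constant depending
only on $m$; their values may change from line to line.

A space $X$ has \emph{property $(V)$} \cite{Pelczynski} if, for every
bounded set $\mathcal K\subseteq X^*$ which is not relatively weakly
compact, there is a weakly unconditionally Cauchy series $\sum x_j$ in $X$
with $\sup_{f\in\mathcal K}|f(x_j)|\not\to0$.  This property passes to
quotients.  Inequality \eqref{eq:quant} passes to metric quotients, as one
sees by composing the functionals with the quotient map.  Applied to a
weak-star null sequence, it gives the Grothendieck property.

We next recall the algebras.  A \emph{nest algebra} consists of all
operators leaving invariant each member of a chain of closed subspaces of a
Hilbert space.

Let $M$ be a $\sigma$-finite von Neumann algebra with a faithful normal
conditional expectation $\E$ onto a von Neumann subalgebra.  A weak-star
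closed unital subalgebra $A\subseteq M$ is \emph{subdiagonal}
\cite{Arveson} if $A\cap A^*=\E(M)$, the space $A+A^*$ is weak-star dense,
and $\E$ is multiplicative on $A$.  (In this definition and in
\eqref{eq:riesz} the star denotes the involution.)  It is \emph{maximal} if
no larger algebra is subdiagonal with respect to $\E$.  It is \emph{finite}
if $M$ has a faithful normal tracial state $\tau$ with $\tau\circ\E=\tau$;
it is then maximal \cite{Exel}.  In the finite case, let $H^p$ and $H^p_0$
be the closures of $A$ and $A\cap\ker\E$ in $L_p(M,\tau)$.  We use the
following facts from \cite{MW} and \cite[Section~8]{PX}:
\begin{equation}\label{eq:riesz}
 L_p(M,\tau)=H^p\oplus(H_0^p)^*\quad(1<p<\infty),\qquad H^2\cap M=A.
\end{equation}
For $p=2$ the sum is orthogonal.

The multiplier algebra of an irreducible \emph{complete Pick space} on a
set $\Omega$ is $\Mult(H)$ for a reproducing kernel Hilbert space $H$ with
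kernel
\begin{equation}\label{eq:kernel}
 k(z,w)=\frac1{1-\langle\beta(z),\beta(w)\rangle},
\end{equation}
where $\beta$ maps $\Omega$ injectively into the open unit ball of a
Hilbert space \cite{AM}.  We use the theorem of Davidson and Hamilton
\cite{DH} that $\Mult(H)$ has property $\mathbb A_1(1)$.  In particular,
every weak-star continuous functional of norm one on $\Mult(H)$ has the
form $x\mapsto\langle xu,v\rangle$, with $\|u\|_H=1$ and
$\|v\|_H\leqslant2$.

We call $A\subseteq M$ \emph{basic} if either $A$ is a finite subdiagonal
algebra of $M$, or $A=\Mult(H)$ and $M=B(H)$ for a kernel
\eqref{eq:kernel} on a finite set.

\begin{proposition}\label{prop:reduction}
Every algebra $A$ in Theorem~\ref{thm:main} is a metric quotient of an
$\ell_\infty$-sum of basic algebras.
\end{proposition}

\begin{proof}
In each case we give basic algebras $A_i$, indexed by a directed set, and
contractions
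$S:A\to(\bigoplus A_i)_\infty$ and $Q:(\bigoplus A_i)_\infty\to A$ with
$QS=\mathrm{id}$.  Limits are taken along an ultrafilter refining the order
filter.

For a nest algebra, an index consists of a finite subchain and a
finite-dimensional subspace $E$ invariant under the orthogonal projections
onto its members.  Let $A_i\subseteq B(E)$ be the corresponding algebra of
block upper triangular matrices, which is finite subdiagonal.  Put
$Sx=(P_Ex|_E)_i$, and let $Q(x_i)$ be the weak-star limit of $x_iP_E$.
Every member of the chain is eventually invariant under $x_iP_E$, so the
limit belongs to $A$.

For $\Mult(H)$, the indices are the finite subsets of $\Omega$, and $A_i$
is the multiplier algebra of the restricted kernel.  Let $S$ be given by
restrictions and $Q$ by pointwise limits.  Both are contractions, because a
function $x$ is a contractive multiplier exactly when the kernel
$(1-x(z)\overline{x(w)})k(z,w)$ is positive on all finite sets.

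A maximal subdiagonal algebra is invariant under the modular group of an
$\E$-invariant faithful normal state \cite{JOS}.  We may therefore use Xu's
version \cite[Sections~2 and~3]{Xu} of Haagerup's reduction theorem
\cite{HJX}.  It provides a von Neumann algebra $R\supseteq M$, a weak-star
closed subalgebra $\widehat A\supseteq A$ of $R$, and normal conditional
expectations $F:R\to M$ and $F_n:R\to R_n$ with the following properties:
$F(\widehat A)=A$; the algebra $A_n=F_n(\widehat A)=\widehat A\cap R_n$ is
finite subdiagonal in $R_n$; and $F_nx\to x$ weak-star for every $x\in R$.
Put $Sx=(F_nx)_n$ and $Q(x_n)=F(w^*\text{-}\lim x_n)$.
\end{proof}

We finish with fractional powers.  A bounded operator $g$ is \emph{strictly
accretive} if $\rho=\re g$ is positive and invertible.  Then
$g=\rho^{1/2}(1+iY)\rho^{1/2}$ with $Y$ self-adjoint, so
\begin{equation}\label{eq:inverse}
 \|\rho^{1/2}g^{-1}\rho^{1/2}\|\leqslant1,\qquad
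 \re g^{-1}\leqslant\rho^{-1}.
\end{equation}
Also $\|1-\varepsilon g\|<1$ for small $\varepsilon>0$.  Hence $g^{-1}$ and
the principal powers $g^z$ lie in every closed unital algebra containing
$g$.

We shall use the three lines theorem in the following form, obtained by
applying it to $e^{z^2}F(z)$.  If a vector-valued holomorphic function $F$
has at most exponential growth on the strip $0\leqslant\re z\leqslant1$,
and $\|F(j+is)\|\leqslant M_je^{\pi|s|}$ for $j=0,1$ and real $s$, then
\begin{equation}\label{eq:three}
 \|F(\alpha)\|\leqslant CM_0^{1-\alpha}M_1^\alpha
 \qquad(0\leqslant\alpha\leqslant1).
\end{equation}

\begin{lemma}\label{lem:powers}
Let $g$ be strictly accretive and let $0<\alpha<1$.  Then:
\begin{enumerate}
\item $\|g^{is}\|\leqslant e^{\pi|s|/2}$ for real $s$;
\item $\re g^\alpha\geqslant(\re g)^\alpha$;
\item $(g^\alpha)^*g^\alpha\leqslant C|g|^{2\alpha}$;
\item if $\alpha<1/2$, then
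$\|(\im g^\alpha)\xi\|\leqslant\tan(\pi\alpha/2)\|(\re g^\alpha)\xi\|$ for
every vector $\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is von Neumann's inequality for the half-plane.  Part (ii) follows
from \eqref{eq:inverse} and
\[
 g^\alpha=\frac{\sin\pi\alpha}{\pi}\int_0^\infty
 \bigl(1-\lambda(\lambda+g)^{-1}\bigr)\lambda^{\alpha-1}\,d\lambda .
\]
For (iii), apply \eqref{eq:three} to $g^z|g|^{-z}$, using (i) and the fact
that $g|g|^{-1}$ is unitary.  Part (iv) is Kato's inequality
\cite[Theorem~1.1]{Kato}.
\end{proof}

\section{Cut-offs and weak compactness}\label{sec:criterion}

In this section $A$ is a closed unital subalgebra of a unital $C^*$-algebra
$M$.

\begin{definition}\label{def:cutoff}
An \emph{$\varepsilon$-cut-off} of $h\in B_A$ is an element $\Phi\in B_A$
with $\|h^*\Phi\|\leqslant\varepsilon$ and
$\|\Phi h^*\|\leqslant\varepsilon$.

The algebra $A$ has the \emph{cut-off property} if for every
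$\varepsilon>0$ there is $\delta(\varepsilon)>0$ such that the following
holds.  Whenever $h_1,\ldots,h_n\in B_A$ and $p_1,\ldots,p_n$ are convex
weights with $\|\sum_jp_j[h_j]\|\leqslant\delta(\varepsilon)$, there are
$\varepsilon$-cut-offs $\Phi_j$ of $h_j$ with
\[
 \Big\|\sum_jp_j\re(1-\Phi_j)\Big\|\leqslant\varepsilon .
\]
We call $\delta$ a \emph{modulus} for $A$.
\end{definition}

\begin{example}
Every unital $C^*$-algebra has the cut-off property with modulus
$\varepsilon^3$.  Indeed, $\Phi=(1+\varepsilon^{-2}[h])^{-1}$ is an
$\varepsilon$-cut-off of $h$, and $1-\Phi\leqslant\varepsilon^{-2}[h]$.
Thus Theorem~\ref{thm:criterion} includes Pfitzner's theorem that von
Neumann algebras have property $(V)$ and are Grothendieck.
\end{example}

Since the definition is expressed in terms of norms, it can be tested
against any state, normal or not.

\begin{lemma}\label{lem:state}
Suppose that $A$ has the cut-off property.  For every state $\varphi$ on
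$M$ and every $\varepsilon>0$ there is a state $\psi$ such that each
$h\in B_A$ with $\psi([h])<\delta(\varepsilon)$ has an
$\varepsilon$-cut-off $\Phi$ with
$\re\varphi(1-\Phi)\leqslant\varepsilon$.
\end{lemma}

\begin{proof}
Let $\mathcal B$ be the set of $h\in B_A$ having no such cut-off; we may
assume that it is non-empty.  By Definition~\ref{def:cutoff}, every convex
combination of the elements $[h]$, $h\in\mathcal B$, has norm greater than
$\delta(\varepsilon)$.  Separate this convex hull from the open convex set
of self-adjoint elements with spectrum in $(-\infty,\delta(\varepsilon))$.
The separating functional is bounded above on the latter set, so it is
positive.  After normalisation it is a state $\psi$ with
$\psi([h])\geqslant\delta(\varepsilon)$ for all $h\in\mathcal B$.
\end{proof}

\begin{proposition}\label{prop:extract}
Suppose that $A$ has the cut-off property.  Let $(f_n)\subseteq B_{A^*}$,
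let $\U$ be a free ultrafilter on $\N$, and put
$f=w^*\text{-}\lim_\U f_n$.  Suppose that $z\in B_{A^{**}}$ and
\[
 0<2\theta<\lim_\U|z(f_n-f)|.
\]
Then for every $\eta>0$ there are $n_1<n_2<\cdots$ and $x_j\in A$ such that
$|f_{n_j}(x_j)|>\theta-\eta$ and
\begin{equation}\label{eq:c0}
 \Big\|\sum_{j\leqslant N}\lambda_jx_j\Big\|
 \leqslant(1+\eta)\max_{j\leqslant N}|\lambda_j|
 \qquad(N\in\N,\ \lambda_j\in\C).
\end{equation}
\end{proposition}

\begin{proof}
We first show that, for every state $\psi$ and every $\delta>0$,
\begin{equation}\label{eq:small}
 \{n:\text{some }h\in B_A\text{ has }\psi([h])<\delta
 \text{ and }|f_n(h)|>\theta\}\in\U.
\end{equation}
Regard $A^{**}$ as a subspace of $M^{**}$.  By Goldstine's theorem and
convexity, $z$ is in the $\sigma$-strong-star closure of $B_A$.  Choose
$y\in B_A$ with $\psi([z-y])<\delta$ and with $|(z-y)(f)|$ so small that
$\lim_\U|(z-y)(f_n)|>2\theta$.  This is possible because
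$\lim_\U(z-y)(f_n)=\lim_\U z(f_n-f)+(z-y)(f)$.  For each $n$ with
$|(z-y)(f_n)|>2\theta$, choose $y'\in B_A$ with $\psi([z-y'])<\delta$ and
$|f_n(y'-y)|>2\theta$.  Since $\psi([\,\cdot\,])^{1/2}$ is a seminorm,
$h=(y'-y)/2$ is as required in \eqref{eq:small}.

Extend $f_n$ to $M$ and write
$f_n(x)=\langle\pi_n(x)\xi_n,\zeta_n\rangle$, where $\pi_n$ is a unital
representation and $\xi_n,\zeta_n$ are unit vectors.  Let $\varphi_n$ be
the average of the two vector states, and put
$\varphi=w^*\text{-}\lim_\U\varphi_n$.  For a contraction $\Phi$ we have
\begin{equation}\label{eq:vectors}
 \|\pi_n(1-\Phi)\xi_n\|^2,\ \|\pi_n(1-\Phi^*)\zeta_n\|^2
 \leqslant4\re\varphi_n(1-\Phi).
\end{equation}
Choose $\varepsilon_j>0$ with $\prod_j(1+3\varepsilon_j)\leqslant1+\eta$
and $4\sum_j(2\varepsilon_j)^{1/2}<\eta$.  Let $\psi_j$ be given by
Lemma~\ref{lem:state} for $\varphi$ and $\varepsilon_j$.

Suppose that $\Phi_1,\ldots,\Phi_{j-1}\in B_A$ have been chosen with
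$\re\varphi(1-\Phi_i)\leqslant\varepsilon_i$.  By \eqref{eq:small}, there
are $n_j>n_{j-1}$ and $h_j\in B_A$ such that
\[
 \psi_j([h_j])<\delta(\varepsilon_j),\qquad |f_{n_j}(h_j)|>\theta,\qquad
 \re\varphi_{n_j}(1-\Phi_i)<2\varepsilon_i\quad(i<j).
\]
Let $\Phi_j$ be an $\varepsilon_j$-cut-off of $h_j$ with
$\re\varphi(1-\Phi_j)\leqslant\varepsilon_j$, and put
\[
 x_j=\Phi_1\cdots\Phi_{j-1}\,h_j\,\Phi_{j-1}\cdots\Phi_1 .
\]
For contractions $T_i$ one has
$\|(1-T_r\cdots T_1)\xi\|\leqslant\sum_i\|(1-T_i)\xi\|$.  Hence
\eqref{eq:vectors} gives
$|f_{n_j}(x_j-h_j)|\leqslant4\sum_{i<j}(2\varepsilon_i)^{1/2}<\eta$.

It remains to prove \eqref{eq:c0}.  If $\|u\|,\|v\|\leqslant r$ and
$\|u^*v\|,\|uv^*\|\leqslant\varepsilon r^2$, then
\[
 \|u+v\|^2\leqslant\|u^*u+v^*v\|+2\varepsilon r^2
 =\left\|\begin{pmatrix}uu^*&uv^*\\vu^*&vv^*\end{pmatrix}\right\|
 +2\varepsilon r^2\leqslant(1+3\varepsilon)r^2 .
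\]
Let $|\lambda_j|\leqslant1$.  Put $y_{N+1}=0$ and
$y_j=\lambda_jh_j+\Phi_jy_{j+1}\Phi_j$ for $j\leqslant N$.  The last
inequality gives
$\|y_j\|\leqslant(1+3\varepsilon_j)\max\{1,\|y_{j+1}\|\}$.  Since
$y_1=\sum_{j\leqslant N}\lambda_jx_j$, this proves \eqref{eq:c0}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Let $\mathcal K\subseteq B_{A^*}$ fail to be relatively weakly compact.  By
Eberlein's theorem it contains a sequence $(f_n)$ with no weak cluster
point.  Its weak-star limit along a free ultrafilter is then not a weak
limit, so Proposition~\ref{prop:extract} applies for some $z$ and $\theta$.
Taking $\eta<\theta$ gives property $(V)$.

Now suppose that $A$ is a dual space.  Let $(f_n)\subseteq B_{A^*}$ and
$z\in B_{A^{**}}$, and put
\[
 c=\limsup_n|z(f_n)|,\qquad d=\sup_{x\in B_A}\limsup_n|f_n(x)|.
\]
We may assume that $c>d$.  Choose a free ultrafilter $\U$ with
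$\lim_\U|z(f_n)|=c$.  The weak-star limit $f$ has norm at most $d$, so
Proposition~\ref{prop:extract} applies whenever $0<2\theta<c-d$.  By
\eqref{eq:c0}, the weak-star sums $J\lambda=\sum_j\lambda_jx_j$ define an
operator $J:\ell_\infty\to A$ of norm at most $1+\eta$.  Regard
$\mu_j=f_{n_j}\circ J$ as finitely additive measures on $\N$.  Rosenthal's
lemma \cite{Rosenthal} gives an infinite set $L$ such that
$|\mu_j|(L\setminus\{j\})<\eta$ for all $j\in L$.  Then
$|f_{n_j}(J1_L)|>\theta-2\eta$ for $j\in L$, and so
$(1+\eta)d\geqslant\theta-2\eta$.  Letting $\eta\to0$ and $2\theta\to c-d$
gives $c\leqslant3d$.
\end{proof}

\section{Construction of cut-offs}\label{sec:construction}

Fix an integer $m$ so large that
\[
 t=\tan\frac{\pi}{2m}\leqslant\frac1{100}.
\]
An \emph{$m$-th root} in a closed unital operator algebra $A$ is an element
$g^{1/m}$ with $g\in A$ strictly accretive.  Positive multiples of $m$-th
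roots are again $m$-th roots.

\begin{lemma}\label{lem:quotient}
Let $a,b$ be $m$-th roots in $A$.  Then $\re a^2\leqslant2a^*a$, and
$a^2+b^2$ is invertible in $A$.  The elements
\[
 \Theta=a(a^2+b^2)^{-1}a,\qquad \Xi=b(a^2+b^2)^{-1}a
\]
satisfy
\[
 \|\Theta\|\leqslant1+6t,\qquad\|\Theta-\Theta^*\|\leqslant12t,\qquad
 \|\Xi\|\leqslant2,\qquad a(1-\Theta)=b\,\Xi .
\]
\end{lemma}

\begin{proof}
Put $x_a=\re a$ and $T_a=i(\im a)x_a^{-1}$.  By Lemma~\ref{lem:powers},
$x_a$ is positive and invertible, and $\|T_a\|\leqslant t$.  We have
\[
 a=(1+T_a)x_a=x_a(1-T_a^*).
\]
Hence $\re a^2=x_a^2-(\im a)^2\leqslant x_a^2\leqslant(1-t)^{-2}a^*a
\leqslant2a^*a$.  Also $a^2=x_a(1+Z_a)x_a$ with $\|Z_a\|\leqslant3t$.

Use the same notation for $b$.  Put $\Sigma=x_a^2+x_b^2$,
$V_a=x_a\Sigma^{-1/2}$ and $V_b=x_b\Sigma^{-1/2}$.  Since
$V_a^*V_a+V_b^*V_b=1$, we have
\[
 a^2+b^2=\Sigma^{1/2}(1+Z)\Sigma^{1/2},\qquad
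 Z=V_a^*Z_aV_a+V_b^*Z_bV_b,\qquad\|Z\|\leqslant3t.
\]
Thus $a^2+b^2$ is strictly accretive and is invertible in $A$.  Moreover,
\[
 \Theta=(1+T_a)V_a(1+Z)^{-1}V_a^*(1-T_a^*),\qquad
 \Xi=(1+T_b)V_b(1+Z)^{-1}V_a^*(1-T_a^*).
\]
As $(1+t)^2/(1-3t)\leqslant1+6t$, we get $\|\Xi\|\leqslant2$, and $\Theta$
is within $6t$ of the positive contraction $V_aV_a^*$.  Finally,
$a(1-\Theta)=\bigl(1-a^2(a^2+b^2)^{-1}\bigr)a=b\,\Xi$.
\end{proof}

The next two lemmas supply majorants in the two kinds of basic algebra.
The regularisation in the first is the one used by Randrianantoanina
\cite{Randri}.

\begin{lemma}\label{lem:subdiag}
Let $A\subseteq M$ be finite subdiagonal.  For every non-zero positive
$x\in M$ there is an $m$-th root $a\in A$ with $\re a^2\geqslant x$ and
$\|a\|_{2m}^2\leqslant C\|x\|_m$.
\end{lemma}

\begin{proof}
Put $\rho=x^{m/2}$, and write $\rho=\rho_++\rho_-$ according to
\eqref{eq:riesz} with $p=4$.  Then $g_0=\rho_++\rho_-^*$ belongs to $H^4$,
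its real part is $\rho$, and $\|g_0\|_2\leqslant2\|\rho\|_2$.  Let
$\varepsilon=1/\|\rho\|$ and $B=1+\varepsilon g_0$.  The argument for
\eqref{eq:inverse} applies in the algebra of operators affiliated with $M$.
It shows that $r=B^{-1}$ is a contraction with
$\re r\leqslant(1+\varepsilon\rho)^{-1}$.

We claim that $r\in A$.  Write $r=r_++r_-$ according to \eqref{eq:riesz}
with $p=4$.  Then $Br_-=1-Br_+$ belongs to $H^2$, so it is orthogonal to
$r_-$.  Hence $0=\re\tau(r_-^*Br_-)\geqslant\|r_-\|_2^2$, and
$r\in H^2\cap M=A$.

The element $g_0r=(1-r)/\varepsilon$ of $A$ has real part at least
$\rho(1+\varepsilon\rho)^{-1}\geqslant\rho/2$.  Therefore
$g=2g_0r+\|\rho\|_2\,1$ is strictly accretive, $\re g\geqslant\rho$, and
$\|g\|_2\leqslant5\|\rho\|_2$.  Put $a=g^{1/m}$.  By
Lemma~\ref{lem:powers} and operator monotonicity,
\[
 \re a^2\geqslant\rho^{2/m}=x,\qquad
 \|a^*a\|_m\leqslant C\|g\|_2^{2/m}\leqslant C\|x\|_m .\qedhere
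\]
\end{proof}

For a kernel \eqref{eq:kernel} on a finite set, both $H$ and $\Mult(H)$
consist of all functions on that set.  We identify a function with its
multiplication operator.  Thus $\|x\|$, $x^*$ and $\re x$ refer to the
operator, while $\|x\|_H$ is the Hilbert space norm.  Since $k-1$ is a
positive kernel, $\|1\|_H\leqslant1$.

\begin{lemma}\label{lem:pick}
Let $H$ have kernel \eqref{eq:kernel} on a finite set.  For every non-zero
$f\in H$ there is a strictly accretive multiplier $g$ with
$\|g\|_H\leqslant3\|f\|_H$ and $\|f/g\|\leqslant2$.
\end{lemma}

\begin{proof}
Let $\mathcal P$ be the cone of multipliers $x$ with $\re x\geqslant0$.
For $u\in H$, define $s_u\in H$ by
$\langle x,s_u\rangle=\langle xu,u\rangle$ for all $x$.  For the real inner
product $\re\langle\cdot,\cdot\rangle$, the dual cone of $\mathcal P$ is
the closed convex cone $\mathcal S$ generated by the $s_u$.

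We first check that $\mathcal S\subseteq\mathcal P$.  This is a known
property of the Sarason function $2s_u-\|u\|_H^2$ \cite{AHMR}; here is the
argument.  We may assume that $\beta$ takes values in $\C^d$.  The row
$R:\C^d\otimes H\to H$ of multiplications by the coordinates of $\beta$ is
a contraction, because $(1-\langle\beta(z),\beta(w)\rangle)k(z,w)=1$.  Put
$u_w=k(\cdot,w)u$ and $v_w=\overline{\beta(w)}\otimes u_w$.  Then
$s_u(z)=\langle u,u_z\rangle$ and $Rv_w=u_w-u$.  Consequently,
\begin{align*}
 s_u(z)+\overline{s_u(w)}
 &=\|u\|_H^2+\langle u_w,u_z\rangle-\langle Rv_w,Rv_z\rangle\\
 &=\|u\|_H^2+\frac{\langle u_w,u_z\rangle}{k(z,w)}
   +\langle(1-R^*R)v_w,v_z\rangle .
\end{align*}
By the Schur product theorem, $(s_u(z)+\overline{s_u(w)})k(z,w)$ is a
positive kernel.  This says that $\re s_u\geqslant0$.

The metric projection onto $\mathcal P$ gives a decomposition $f=p-s$ with
$p\in\mathcal P$, $s\in\mathcal S$ and $\re\langle p,s\rangle=0$.  Put
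$f'=p+s$.  Then $\|f'\|_H=\|f\|_H$ and $\pm\re f\leqslant\re f'$.  Apply
the same construction to $if$, and put
\[
 g=f'+(if)'+\|f\|_H\,1,\qquad\rho=\re g .
\]
Then $g$ is strictly accretive and $\|g\|_H\leqslant3\|f\|_H$.  Both
$\pm\re f$ and $\pm\im f$ are at most $\rho$, so
$\|\rho^{-1/2}f\rho^{-1/2}\|\leqslant2$.  Let $q=fg^{-1}=g^{-1}f$.  These
two expressions and \eqref{eq:inverse} give
\[
 \|\rho^{-1/2}q\rho^{1/2}\|\leqslant2,\qquad
 \|\rho^{1/2}q\rho^{-1/2}\|\leqslant2 .
\]
The three lines theorem for the bounded function $\rho^zq\rho^{-z}$ on
$|\re z|\leqslant1/2$ yields $\|q\|\leqslant2$.
\end{proof}

For a basic algebra $A\subseteq M$, let $\mathfrak S$ be the convex set of
states $\tau(D\,\cdot)$ with $D\in M$ in the subdiagonal case, and the set
of all states in the Pick case.  In both cases these states are normal, and
they determine the norms of positive elements.

\begin{proposition}\label{prop:one-state}
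Let $A\subseteq M$ be basic.  For every $\varphi\in\mathfrak S$ there is a
state $\psi$ such that each $h\in B_A$ has a $13t$-cut-off $\Phi$ with
\[
 |\varphi(1-\Phi)|\leqslant6t+C_m\psi([h])^{1/(2m)} .
\]
\end{proposition}

\begin{proof}
For $h=0$ take $\Phi=1$.  For $h\neq0$ we shall choose $m$-th roots $a,b$
such that the element $\Theta$ of Lemma~\ref{lem:quotient} satisfies
\begin{equation}\label{eq:goal}
 \|h\Theta\|\leqslant t,\qquad
 \min\{\|h^*\Theta\|,\|\Theta h\|\}\leqslant t,\qquad
 |\varphi(1-\Theta)|\leqslant C_m\psi([h])^{1/(2m)} .
\end{equation}
Since $\|\Theta-\Theta^*\|\leqslant12t$, both $\|h^*\Theta\|$ and
$\|\Theta h^*\|$ are then at most $13t$.  So $\Phi=\Theta/(1+6t)$ has the
required properties.

\emph{The subdiagonal case.}  Let $\varphi=\tau(D\,\cdot)$.  Apply
Lemma~\ref{lem:subdiag} to $D^{1/m}$ to obtain $a$.  Then
$D^{1/m}\leqslant2a^*a$ and $\|a\|_{2m}\leqslant C$.  Put $e=aa^*$ and
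$\psi=\tau(e^m\,\cdot)/\tau(e^m)$.

Given $h$, put $w=[h]$ and $K=3/t$, and apply Lemma~\ref{lem:subdiag} to
$K^2a^*wa$ to obtain $b$.  Since $K^2a^*wa\leqslant2b^*b$, we have
\[
 K\|w^{1/2}\Theta\|\leqslant\sqrt2\,\|\Xi\|\leqslant3 .
\]
Hence $\|h\Theta\|\leqslant t$ and $\|h^*\Theta\|\leqslant t$.  H\"older's
inequality and Lemma~\ref{lem:quotient} give
\[
 |\varphi(1-\Theta)|\leqslant\|D^{1/(2m)}(1-\Theta)\|_{2m}
 \leqslant\sqrt2\,\|b\,\Xi\|_{2m}\leqslant CK\|a^*wa\|_m^{1/2}.
\]
Jensen's trace inequality \cite{BK} states that
$\tau((c^*ec)^m)\leqslant\tau(c^*e^mc)$ for every contraction $c\in M$.
Taking $c=(w/2)^{1/2}$, we obtain
\[
 \|a^*wa\|_m^m=\tau\bigl((w^{1/2}ew^{1/2})^m\bigr)
 \leqslant2^{m-1}\tau(e^mw)\leqslant C_m\psi(w).
\]
This proves \eqref{eq:goal}.

\emph{The Pick case.}  Write $\varphi(x)=\langle xu,v\rangle$ for $x\in A$,
with $\|u\|_H=1$ and $\|v\|_H\leqslant2$.  Apply Lemma~\ref{lem:pick} to
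$u$ to obtain $g$, and let $\psi$ be the vector state of $g/\|g\|_H$.

Given $h$, apply Lemma~\ref{lem:pick} to $hg$ to obtain $g_1$.  Thus
\[
 \|hg/g_1\|\leqslant2,\qquad
 \|g_1\|_H\leqslant3\|hg\|_H\leqslant9\psi([h])^{1/2}.
\]
Apply \eqref{eq:three} to $hg^zg_1^{-z}$ in the operator norm and to
$g_1^zg^{1-z}$ in the norm of $H$.  By Lemma~\ref{lem:powers}(i) and
commutativity, there is an absolute constant $\kappa$ with
\[
 \|hg^{1/m}g_1^{-1/m}\|\leqslant\kappa,\qquad
 \|g_1^{1/m}g^{1-1/m}\|_H\leqslant\kappa\|g_1\|_H^{1/m}.
\]
Put $K=2\kappa/t$, $a=g^{1/m}$ and $b=Kg_1^{1/m}$.  Then
$h\Theta=\Theta h=(ha/b)\,\Xi$ has norm at most $t$.  Moreover,
$(1-\Theta)u=(u/g)\,\Xi\,(bg/a)$, and so
\[
 |\varphi(1-\Theta)|\leqslant2\|(1-\Theta)u\|_H
 \leqslant8K\kappa\|g_1\|_H^{1/m}\leqslant C_m\psi([h])^{1/(2m)} .
\]
This proves \eqref{eq:goal} in the second case.
\end{proof}

A minimax argument now removes the dependence on the state.

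\begin{theorem}\label{thm:basic}
All basic algebras have the cut-off property, with a common modulus.
\end{theorem}

\begin{proof}
Given $\varepsilon>0$, choose $m$ with $13t\leqslant\varepsilon$, and then
$\delta>0$ with $6t+C_m\delta^{1/(2m)}\leqslant\varepsilon$, where $C_m$ is
the constant of Proposition~\ref{prop:one-state}.  Suppose that
$\|\sum_jp_j[h_j]\|\leqslant\delta$.  The tuples $(\Phi_j)$ of
$\varepsilon$-cut-offs of the $h_j$ form a weak-star compact convex set
$\mathcal C$.  The function
\[
 G((\Phi_j),\varphi)=\sum_jp_j\re\varphi(1-\Phi_j)
\]
on $\mathcal C\times\mathfrak S$ is affine in each variable and continuous
in the first.  For each $\varphi$, Proposition~\ref{prop:one-state} and
concavity give
\[
 \min_{\mathcal C}G(\cdot,\varphi)\leqslant
 6t+C_m\psi\Big(\sum_jp_j[h_j]\Big)^{1/(2m)}\leqslant\varepsilon .
\]
By Ky Fan's minimax theorem \cite{Fan}, one tuple satisfies
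$G((\Phi_j),\varphi)\leqslant\varepsilon$ for all $\varphi\in\mathfrak S$.
The element $\sum_jp_j\re(1-\Phi_j)$ is positive, so its norm is at most
$\varepsilon$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:uniform}]
Let $A_i\subseteq M_i$ be any family of basic algebras.  The conditions in
Definition~\ref{def:cutoff} can be checked coordinatewise.  Hence, by
Theorem~\ref{thm:basic}, the subalgebra $(\bigoplus A_i)_\infty$ of
$(\bigoplus M_i)_\infty$ has the cut-off property.  It is a dual space, so
by Theorem~\ref{thm:criterion} it has property $(V)$ and satisfies
\eqref{eq:quant}.

Let $\mathcal Q$ be the class of metric quotients of such sums.  Every
member of $\mathcal Q$ has property $(V)$ and satisfies \eqref{eq:quant},
and is therefore Grothendieck.  By Proposition~\ref{prop:reduction},
$\mathcal Q$ contains all the algebras in Theorem~\ref{thm:main}, which
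proves that theorem.

The class $\mathcal Q$ is closed under $\ell_\infty$-sums and metric
quotients, and hence under ultraproducts.  It is also closed under taking
biduals, because $X^{**}$ is isometric to a $1$-complemented subspace of an
ultrapower of $X$ \cite{Heinrich}.  Finally, a weakly Cauchy sequence in
the dual of a Grothendieck space converges weak-star, and therefore weakly.
This proves Theorem~\ref{thm:uniform}.
\end{proof}

\end{document}
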